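\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand\bC{\mathbb C}
\newcommand\bR{\mathbb R}
\newcommand\bF{\mathbb F}
\newcommand\CA{\mathcal A}
\newcommand\CH{\mathcal H}
\newcommand\CN{\mathcal N}
\newcommand\CO{\mathcal O}
\newcommand\CP{\mathcal P}
\newcommand\CT{\mathcal T}
\newcommand\CW{\mathcal W}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\fc{\mathfrak c}
\newcommand\fd{\mathfrak d}
\newcommand\fp{\mathfrak p}
\newcommand\fs{\mathfrak s}
\newcommand\oN{\overline N}
\newcommand\oP{\overline P}
\newcommand\oU{\overline U}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\ind{ind}
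\DeclareMathOperator\Irr{Irr}
\DeclareMathOperator\Rep{Rep}

\begin{document}

\title[Unitary representations and affine Hecke algebras]{Unitary representations of reductive $p$-adic groups and affine Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Barbasch--Moy correspondence of unitarity to every Bernstein block of every connected reductive group over a nonarchimedean local field, and of every finite central cover of such a group. Each block is equivalent to the category of modules over a twisted extended affine Hecke algebra with unequal parameters, in such a way that a representation is unitary if and only if its module is. No assumption is made on the residual characteristic, the ramification, the depth or the central character. The equivalence extends to a strong Morita equivalence of the maximal $C^*$-completions. In place of signature characters, the proof uses an orthogonal decomposition indexed by points of the Bruhat--Tits building.
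\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}\label{s:alg}
Let $F$ be a nonarchimedean local field of any characteristic, and let $\mathbf G$ be a connected reductive $F$-group. Throughout, $G$ is $\mathbf G(F)$ or, more generally, a topological central extension of $\mathbf G(F)$ by a finite group. The category of smooth complex representations of $G$ is the product of its Bernstein blocks $\Rep_\fs(G)$ (\cite{BD}). Much of what is known about the unitary dual of $G$ was found by moving the question from a block to an affine Hecke algebra. We prove that this can be done for every $G$ and every $\fs$.

The algebras which occur are the following. Let $\CW$ be a discrete cocompact group of isometries of a Euclidean space, with a decomposition $\CW=W_a\rtimes\Omega$. Here $(W_a,S)$ is a product of irreducible affine Weyl groups, possibly trivial, and $\Omega$ preserves $S$. Let $q_s>1$, $s\in S$, be real numbers which agree on $\CW$-conjugate reflections, and let $\natural$ be a $U(1)$-valued $2$-cocycle on $\Omega$. The algebra $\CH(\CW,q,\natural)$ has invertible generators $T_s$, $s\in S$, and $T_\omega$, $\omega\in\Omega$, subject to the braid relations and to
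\begin{equation}\label{e:rel}
\begin{gathered}
(T_s-q_s)(T_s+1)=0,\\
T_\omega T_{\omega'}=\natural(\omega,\omega')T_{\omega\omega'},\qquad T_\omega T_sT_\omega^{-1}=T_{\omega s\omega^{-1}}.
\end{gathered}
\end{equation}
Its $*$-operation is given by $T_s^*=T_s$ and $T_\omega^*=T_\omega^{-1}$. A module, or a smooth representation of $G$, is called \emph{unitary} if it has a positive definite invariant Hermitian form.

\subsection{}
Barbasch and Moy (\cite{BM1,BM2}) proved that an irreducible Iwahori-spherical representation of a split group is unitary exactly when its Iwahori--Hecke module is. Their argument expresses signatures in terms of tempered representations, and it depends on a linear independence property of the tempered modules. Ciubotaru (\cite{Ci1}) obtained this property for the geometric graded Hecke algebras with unequal parameters. He used it to treat the unipotent representations with real central character, and he computed the unitary duals of the algebras of types $G_2$ and $F_4$ which arise there.

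The correspondence was extended in \cite{BC} to types whose Hecke algebra is an extended affine Hecke algebra with geometric parameters, and in \cite{Ci2} to the so-called rigid types. Every irreducible representation contains a rigid type, but the Hecke algebra of that type is not known in general. To arrive at an affine Hecke algebra one has relied on explicit constructions of types. These are available in depth zero (\cite{Mo,MP}), for tame groups when $p$ does not divide the order of the Weyl group (\cite{Fi,AFMO}), and for certain families of classical groups (see \cite{SY} and its references).

Without types, Solleveld (\cite{So}) described the finite length part of every block of a linear group by means of graded Hecke algebras. His equivalences preserve temperedness, and in certain cases they are known to preserve Hermitian duals (\cite{OS}). The description of unitarity is one of the questions raised in the introduction of \cite{So}, and it is left open there.

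\subsection{}\label{s:main}
Let $\CH(G)$ be the convolution algebra of locally constant compactly supported functions on $G$, with $f^*(g)=\overline{f(g^{-1})}$. Our main result is the following.

\begin{theorem}
For every Bernstein block $\Rep_\fs(G)$ there is a self-adjoint idempotent $e\in\CH(G)$, supported on a compact open subgroup, with the following properties.
\begin{enumerate}
\item[(a)] $e\CH(G)e$ is $*$-isomorphic to an algebra $\CH_\fs=\CH(\CW,q,\natural)$.
\item[(b)] $\pi\mapsto e\pi$ is an equivalence between $\Rep_\fs(G)$ and the category of $\CH_\fs$-modules.
\item[(c)] For $\pi\in\Rep_\fs(G)$, restriction is a bijection from the invariant Hermitian forms on $\pi$ to those on $e\pi$. A form is positive definite if and only if its restriction is.
\end{enumerate}
In particular, $\pi$ is unitary if and only if $e\pi$ is unitary.
\end{theorem}

Let $C^*(G)_\fs$ be the summand of the full group $C^*$-algebra which corresponds to $\fs$.

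\begin{corollary}
\begin{enumerate}
\item[(i)] $C^*(G)_\fs$ is strongly Morita equivalent to the enveloping $C^*$-algebra of $\CH_\fs$. Hence the part of the unitary dual of $G$ which lies in $\fs$ is homeomorphic to the unitary dual of $\CH_\fs$.
\item[(ii)] An irreducible $\pi\in\Rep_\fs(G)$ is unitary if and only if the operators $T_\omega$, $\omega\in\Omega$, form a bounded set in $\End(e\pi)$, and $e\pi$ has an inner product for which all $T_s$, $s\in S$, are self-adjoint.
\end{enumerate}
\end{corollary}

\noindent{\bf Remarks.}

\noindent a) By (i), two blocks with the same data $(\CW,q,\natural)$ have homeomorphic unitary duals. They may belong to different groups over different fields, and either group may be nonlinear.

\noindent b) By (ii), the unitarity problem for all these groups comes down to the one for the ordinary affine Hecke algebras of $(W_a,S)$. The latter is the subject of \cite{BM2,Ci1}.

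\noindent c) Part (c) of the theorem does not require $\pi$ to be admissible.

\noindent d) The idempotent $e$ comes from a type in the sense of \cite{BK}, so the proof has to produce types in all cases. For a cuspidal block this amounts to compact induction. Our construction is not explicit. We do not compute $q$ or $\natural$, and we do not classify the unitary $\CH_\fs$-modules.

\subsection{}
The proof rests on a single geometric property. We attach to $\fs$ a flat $\bF$ in the building, and a representation $\rho_\fc$ of the fixer of each alcove $\fc$ of $\bF$. The property is that \emph{any two $G$-conjugates of the $\rho_\fc$ which intertwine lie on a common conjugate of $\bF$}. To find $\bF$, we descend through the Moy--Prasad filtration, and at each level we keep the largest flat along which a given representation has vectors fixed by two opposite unipotent groups.

The Hecke algebra is then computed by crossing the walls of $\bF$. For unitarity, we order the conjugates of the alcoves by their distance from a base point, and orthogonalize. The property above implies that each step of the orthogonalization takes place in the group algebra of a compact subgroup, where positivity is easy to check.

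Several ingredients come from earlier work. Lemma \ref{s:split} is due to Crisp, Meir and Onn (\cite{CMO}; see also \cite{Da}). The first and the last step of the descent are modelled on \cite{MP}. The wall crossing argument goes back to \cite{HL,Mo}, and it is axiomatized in \cite{AFMO}. Systems of idempotents on the building were introduced in \cite{SS,MS}, and the distance from a base point is used to filter the building in \cite{BS}.

\subsection{}
Section \ref{sec:prelim} collects the facts about buildings that we need, and two lemmas on compact groups. In section \ref{sec:flat} we construct the flat. Parts (a) and (b) of theorem \ref{s:main} are proved in section \ref{sec:hecke}. Part (c) and the corollary are proved in section \ref{sec:forms}.

\section{Preliminaries}\label{sec:prelim}

\subsection{}
The Levi, parabolic and Moy--Prasad subgroups of $G$ are the inverse images of those of $\mathbf G(F)$. Unipotent radicals lift canonically to $G$, compatibly with conjugation and inclusions (\cite{MW}, Appendix I), and we always use these lifts. For a Levi subgroup $M$, let $\CP(M)$ be the set of parabolic subgroups $P=MN$. The opposite of $P$ is $\oP=M\oN$.

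If $H$ is a compact subgroup, $e_H$ denotes its Haar probability measure, and $e_\tau$ the central idempotent of $\tau\in\Irr H$. We regard these as measures on $G$. Two irreducible representations $\tau,\tau'$ of compact open subgroups $K,K'$ \emph{intertwine} if $e_\tau e_{\tau'}\ne0$, or equivalently, if $\Hom_{K\cap K'}(\tau',\tau)\neq0$.

\subsection{}\label{s:building}
Let $X$ be the enlarged building, with an invariant CAT(0) metric, and let $G_x$ be the stabilizer of $x\in X$. For a Levi subgroup $M$, let $X_M\subset X$ be its building. The real span $\fa_M$ of the rational central cocharacters of $M$ acts on $X_M$ by translations, which commute with $M$. We call $x+\fa_M$, $x\in X_M$, a \emph{flat}. For $P\in\CP(M)$, let $\fa_P^+\subset\fa_M$ be the open cone on which the roots of $N$ are positive. Then $P$ is the stabilizer of the end of the ray $x+\bR_{\ge0}v$, for any $v\in\fa_P^+$.

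The \emph{walls} of a flat are the hyperplanes cut out in it by affine roots. They divide the flat into \emph{alcoves}, whose faces of codimension one are called \emph{panels}. Thus the alcoves are those intersections with facets of $X$ which are open in the flat. We write $K_\fc$ for the pointwise fixer of an alcove or panel $\fc$.

For $r\ge 0$, let $G_{x,r+}$ be the Moy--Prasad subgroup, and put $N_{x,r+}=N\cap G_{x,r+}$. We use the following standard facts; see \cite{BT}, \S\S6.4, 7.1, 7.4, \cite{KP}, \S13.2, and \cite{AB}, Theorem 11.53.

\begin{enumerate}
\item[(B1)] $G_{x,r+}$ is a compact open normal subgroup of $G_x$. It fixes every facet whose closure contains $x$.
\item[(B2)] If $s>r$, then $G_{y,s+}\subset G_{x,r+}$ for all $y$ near $x$. If $x,y\in X_M$ and $(y,s)$ is near $(x,r)$, then $N_{x,r+}\subset N_{y,s+}$.
\item[(B3)] Along the flats of $M$, let $K_x$ denote one of the two families
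\[
K_x=G_{x,r+}\quad(r\text{ fixed}),\qquad\text{or}\qquad K_x=K_\fc\quad(x\text{ in an alcove }\fc).
\]
Put $N_x=N\cap K_x$ and $M_x=M\cap K_x$. In the second case, $N_x=N\cap G_x=N_{x,0+}$ and $M_x=M\cap G_x$. In both cases,
\[
K_x=N_xM_x\oN_x,\qquad N'_x=(N'_x\cap N)(N'_x\cap\oN)\quad\text{for }P,P'\in\CP(M).
\]
If $y\in x+\overline{\fa_P^+}$, then $M_x=M_y$, $N_x\subset N_y$ and $\oN_y\subset\oN_x$.
\item[(B4)] If $M,M'$ are Levi factors of $P=MN$ and $x\in X_M\cap X_{M'}$, then $M'=uMu^{-1}$ with $u\in N\cap G_x$.
\item[(B5)] Every geodesic line lies in an apartment. Any two apartments are conjugate by an element which fixes their intersection.
\end{enumerate}

We say that $x\in X_M$ is \emph{$M$-regular at level $r$} if the Moy--Prasad filtration at $x$ has no jump at $r$ on $N$, for all $P=MN\in\CP(M)$. For $r=0$, this means that $x$ lies in an alcove of $x+\fa_M$. On a segment with direction in some $\fa_P^+$, all but finitely many points are $M$-regular at a given level.

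\subsection{}\label{s:split}
In the next two lemmas, $K_x$ is either family in (B3).

\begin{lemma}
Let $x\in X_M$ and $\tau\in\Irr K_x$. Suppose that $\tau^{N_x}\ne0$ and $\tau^{\oN_x}\neq0$ for one $P\in\CP(M)$. Then the same holds for all $P\in\CP(M)$. The spaces $\tau^{N_x}$ afford one and the same irreducible representation $\tau_M$ of $M_x$, and $e_{N_x}:\tau^{\oN_x}\to\tau^{N_x}$ is bijective. The map $\tau\mapsto\tau_M$ is a bijection from the set of such $\tau$ onto $\Irr M_x$.
\end{lemma}

In this situation we say that $\tau$ \emph{splits along $M$}.

\begin{proof}
Let $\sigma\in\Irr M_x$. The constituents of $\Ind_{M_x\oN_x}^{K_x}\sigma$ are the $\tau$ with $\sigma\subset\tau^{\oN_x}$. Since $K_x=M_x\oN_xN_x$, the $N_x$-fixed vectors of this induced representation form a single copy of $\sigma$. So exactly one constituent $\tau$ has $N_x$-fixed vectors, and $\tau^{N_x}\cong\sigma$. Together with the same statement for $\oP$, this gives the irreducibility and the bijection for the pair $P,\oP$.

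As $\tau$ is spanned by $N_x\tau^{\oN_x}$, the operator $e_{N_x}e_{\oN_x}$ is nonzero on $\tau$. For $P'\in\CP(M)$, (B3) gives $e_{N_x}e_{\oN_x}=e_{N_x}e_{N'_x}e_{\oN_x}$. Hence $e_{N'_x}:\tau^{\oN_x}\to\tau^{N'_x}$ is nonzero for every $P'$, and the remaining assertions follow.
\end{proof}

\subsection{}\label{s:transport}
Let $x,y\in X_M$, $P\in\CP(M)$, $\tau\in\Irr K_x$ and $\tau'\in\Irr K_y$.

\begin{lemma}
\begin{enumerate}
\item[(a)] If $y\in x+\overline{\fa_P^+}$ and $\tau'^{N_y}\ne0$, then restriction gives an injection
\[
\Hom_{K_x\cap K_y}(\tau',\tau)\hookrightarrow\Hom_{M_x}(\tau'^{N_y},\tau^{N_x}).
\]
\item[(b)] Suppose that $\tau,\tau'$ split along $M$, that $N_x\subset N_y$ and $\oN_y\subset\oN_x$, and that $e_{\tau_M}e_{\tau'_M}\neq0$. Then $\tau$ and $\tau'$ intertwine.
\item[(c)] Suppose that $\tau,\tau'$ split along $M$, that $y\in x+\fa_M$, and that $z\in[x,y]$. If $\sigma\in\Irr K_z$ intertwines with both $\tau$ and $\tau'$, then $\sigma$ splits along $M$ and $\sigma_M\cong\tau_M\cong\tau'_M$.
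\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (B3), $K_y=(K_x\cap K_y)N_y$. So $\tau'^{N_y}$ generates $\tau'$ under $K_x\cap K_y$. Its image in $\tau$ is fixed by $N_x$, because $N_x\subset N_y$.

(b) The measure $f=e_{\oN_x}e_{\tau_M}e_{\tau'_M}e_{N_y}$ is nonzero, since $\oN\times M\times N\to G$ is injective. We have $f=(e_{\oN_x}e_{\tau_M}e_{N_x})\,e_{\tau'_M}e_{N_y}$. By lemma \ref{s:split}, the first factor vanishes in every irreducible representation of $K_x$ other than $\tau$. So $e_\tau f=f$, and likewise $fe_{\tau'}=f$. Therefore
\[
0\ne e_\tau fe_{\tau'}=e_{\oN_x}e_{\tau_M}\,(e_\tau e_{\tau'})\,e_{\tau'_M}e_{N_y}.
\]

(c) Choose $P$ with $y-x\in\overline{\fa_P^+}$. Apply (a) to $(z,y,P)$ and to $(z,x,\oP)$.
\end{proof}

\section{The flat of a representation}\label{sec:flat}

In this section and the next, $V$ is a fixed irreducible smooth representation of $G$.

\subsection{}\label{s:frames}
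Suppose that integers $k_0\ge\dots\ge k_i$, with $k_0=\dim X$, and real numbers $s_0\ge\dots\ge s_i\ge0$ are given.

\begin{definition}
A \emph{frame of stage $i$} at $x\in X$ is a chain of parabolic subgroups $P_0\subset\dots\subset P_i$ with Levi factors $M_0\subset\dots\subset M_i$, such that $\dim\fa_{M_j}=k_j$ and $x\in X_{M_0}$. Put
\[
U=\prod_{j\le i}(N_j)_{x,s_j+},\qquad\oU=\prod_{j\le i}(\oN_j)_{x,s_j+}.
\]
A representation \emph{carries} the frame if $e_Ue_{\oU}$ is nonzero on it.
\end{definition}

The factors of $U$ are normalized by $P_0\cap G_x$, so $U$ is a compact group, and so is $\oU$. A representation which carries the frame also satisfies $e_{U'}e_{\oU'}\neq0$ for all closed subgroups $U'\subset U$ and $\oU'\subset\oU$.

Write $M=M_i$ and $N=N_i$. Let $K_x=G_{x,s_i+}$; if $s_i=0$, we also allow the second family in (B3). Then $U=N_x(U\cap M)$ and $\oU=(\oU\cap M)\oN_x$. By lemma \ref{s:split}, a representation $\tau\in\Irr K_x$ carries the frame if and only if
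\begin{equation}\label{e:carry}
\tau\text{ splits along }M,\quad\text{and}\quad e_{U\cap M}\,e_{\oU\cap M}\ne0\text{ on }\tau_M.
\end{equation}
The second condition involves only $\tau_M$ and the subgroups $P_j\cap M$. It does not depend on the choice of $P_i\in\CP(M)$, nor on the position of $x$ in $x+\fa_M$.

\subsection{}\label{s:numbers}
We now define the numbers $k_i$ and $s_i$ from $V$, starting with $k_0=\dim X$.

\begin{enumerate}
\item[(S)] Given $k_0,\dots,k_i$ and $s_0,\dots,s_{i-1}$, let $s_i\ge0$ be the least number for which $V$ carries a frame of stage $i$.
\item[(K)] Given also $s_i$, let $k_{i+1}$ be the largest value of $\dim\fa_L$, where $L$ is a Levi subgroup with this property: $V$ carries a frame of stage $i$ with $M_i\subset L$, at a point which is $L$-regular at level $s_i$.
\end{enumerate}

Let us check that this makes sense. In (K), the group $L=G$ always qualifies. In (S) for $i=0$, any sufficiently large number qualifies, because $V$ is smooth.

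Suppose that $s_i>0$, and take a frame and a group $L$ which realize the maximum in (K). By \eqref{e:carry}, we may assume that $P_i$ lies in some $Q\in\CP(L)$. Append $Q$ to the frame, with a level slightly smaller than $s_i$. By regularity, $U$ and $\oU$ do not change. So (S) can be applied at stage $i+1$, and it gives $s_{i+1}<s_i$. Moreover $k_{i+1}<k_i$, for otherwise $L=M_i$, and we could have lowered $s_i$.

The minimum in (S) is attained. Indeed, up to conjugacy there are finitely many chains $(P_j,M_j)$, and $M_0$ acts cocompactly on the apartment $X_{M_0}$. We can therefore pass to a limit of points and levels. By (B2), the groups $U,\oU$ at the limit are contained in the nearby ones, so $V$ carries the limit frame.

Since the $k_i$ decrease strictly, we reach a first index $m$ with $s_m=0$. We apply (K) once more to define $k_{m+1}$, and we put $s_{m+1}=0$.

\begin{definition}
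Let $0\le i\le m+1$. An \emph{$i$-type} is a triple $(x,M,\tau)$, where $\tau\in\Irr K_x$ carries a frame of stage $i$ at $x$ with $M_i=M$. Here $K_x=G_{x,s_i+}$ if $i\le m$. If $i=m+1$, we require $x$ to lie in an alcove $\fc$ of $x+\fa_M$, and $K_x=K_\fc$.
\end{definition}

By construction, $V$ contains an $i$-type for every $i$.

\subsection{}\label{s:flat}
The next result is the geometric property mentioned in the introduction.

\begin{proposition}
Let $(x,M,\tau)$ and $(y,M',\tau')$ be $i$-types which intertwine, and assume that $\tau$ occurs in $V$. Then there is a Levi subgroup $M''$, with $x\in X_{M''}$ and $y\in x+\fa_{M''}$, such that $(x,M'',\tau)$ and $(y,M'',\tau')$ are $i$-types, and
\begin{equation}\label{e:conj}
u\cdot(M,\tau_M)=(M'',\tau_{M''})=(M'',\tau'_{M''})=u'\cdot(M',\tau'_{M'})
\end{equation}
for some $u\in G_x$ and $u'\in G_y$. If $i=m+1$, we may take $u\in K_x$ and $u'\in K_y$.
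\end{proposition}

\begin{proof}
We use induction on $i$.

\smallskip\noindent\emph{Step 1.} Choose an alcove of $x+\fa_M$ with $x$ in its closure, and let $\CO$ be its intersection with a small ball around $x$. Define $\CO'\subset y+\fa_{M'}$ in the same way. Each of $\CO,\CO'$ lies in one facet, so some apartment $\CA$ contains $\CO,\CO',x$ and $y$.

Pick $x'\in\CO$ and $y'\in\CO'$ in general position, so that every root of $\CA$ which vanishes at $d=y'-x'$ vanishes on all of $\CO'-\CO$. Let $\fa$ be the common kernel of these roots. The affine space $x'+\fa$ contains $\CO$ and $\CO'$, hence also $x$ and $y$. As the balls are small, a root which is positive on $d$ is nonnegative on $y-x$.

\smallskip\noindent\emph{Step 2.} We claim that $\dim\fa\le k_i$. This is clear for $i=0$, so let $i>0$.

The group $K_x$ fixes $x'$, and it contains $G_{z,s_{i-1}+}$ for all $z$ near $x'$. For $i\le m$ this follows from (B1), (B2) and $s_{i-1}>s_i$. For $i=m+1$ it follows from (B1). In particular, $K'=G_{x',s_{i-1}+}$ is a normal subgroup of $K_x$.

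Take a frame carried by $\tau$ with $M_i=M$, delete its last term, and move its base point to $x'$. This does not enlarge $U$ or $\oU$: their parts in $M$ are unchanged, and their parts in $N_i$ and $\oN_i$ remain inside $K_x$. So some constituent of $\tau|_{K'}$ carries a frame of stage $i-1$ at $x'$. By Clifford theory, every constituent does. The same applies to $\tau'$ at $y'$.

Choose such constituents $\sigma$ of $\tau$ and $\sigma'$ of $\tau'$ with $e_\tau e_\sigma e_{\sigma'}e_{\tau'}\ne0$. Then $\sigma$ occurs in $V$ and intertwines with $\sigma'$. By induction, there is a Levi subgroup $M^\flat$, with $y'\in x'+\fa_{M^\flat}$, such that $(x',M^\flat,\sigma)$ and $(y',M^\flat,\sigma')$ are $(i-1)$-types. Let $L\supset M^\flat$ be the centralizer of the vector $y'-x'\in\fa_{M^\flat}$. By (B5), $\dim\fa_L=\dim\fa$.

Take $z\in[x',y']$ near $x'$ which is $L$-regular at level $s_{i-1}$. There is $\sigma_z\in\Irr G_{z,s_{i-1}+}$ with
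\[
e_\tau e_\sigma e_{\sigma_z}e_{\sigma'}e_{\tau'}\ne0.
\]
By lemma \ref{s:transport}(c) and \eqref{e:carry}, $(z,M^\flat,\sigma_z)$ is an $(i-1)$-type. The first three idempotents are supported on $K_x$, and $e_\tau$ is central there. So $\sigma_z$ occurs in $\tau$, and hence in $V$. The definition (K) of $k_i$ now gives $\dim\fa_L\le k_i$, as claimed.

\smallskip\noindent\emph{Step 3.} Since $\CO$ and $\CO'$ have dimension $k_i$, they are open in $x'+\fa$. If $M=G$, then $M'=G$, $y\in x+\fa_G$ and $\tau=\tau'$, and we are done. Otherwise $d\neq 0$.

In $\CA$, the segment $[x',y']$ can be prolonged a little beyond $y'$ inside $\CO'$. Continue it as a straight ray in the flat $y+\fa_{M'}$. In the same way, continue it beyond $x'$ as a ray in $x+\fa_M$. The result is a local geodesic, hence a geodesic line. By (B5) it lies in an apartment, which contains the closed facets of $x'$ and $y'$. We may therefore assume that this apartment is $\CA$.

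The stabilizers $P'$ and $\oP$ of the forward and backward ends of the line are opposite parabolic subgroups. Their common Levi factor $M''$ satisfies $\fa_{M''}=\fa$. By step 1, $y$ lies in $x+\fa_{M''}$, and $y-x$ lies in the closed cone of $P'$. Since $\dim\fa=k_i$, the directions of the two rays are regular in $\fa_{M'}$ and in $\fa_M$. Hence $P'\in\CP(M')$ and $\oP\in\CP(M)$. Let $N'$ and $\oN$ be their unipotent radicals. By (B4),
\[
M''=uMu^{-1}=u'M'u'^{-1},\qquad u\in\oN\cap G_x,\quad u'\in N'\cap G_y.
\]
If $i=m+1$, then $u\in K_x$ and $u'\in K_y$ by (B3). So, for every $i$, the groups $K_x$ and $K_y$ belong to the family (B3) along $x+\fa_{M''}$.

\smallskip\noindent\emph{Step 4.} We know that $\tau^{\oN_x}\ne0$ and $\tau'^{N'_y}\neq0$. Lemma \ref{s:transport}(a), applied to $P'$ and to $\oP$, shows that $\tau^{N'_x}\ne0$ and $\tau'^{\oN_y}\neq0$. Thus $\tau$ and $\tau'$ split along $M''$, and the same lemma gives $\tau_{M''}\cong\tau'_{M''}$.

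Both $\tau_M$ and $\tau_{M''}$ are realized on $\tau^{\oN_x}$. The group $\oP\cap K_x$ acts on this space through its quotient by $\oN_x$, and conjugation by $u$ is trivial on that quotient. Hence $\tau_{M''}\cong u\cdot\tau_M$. Similarly $\tau'_{M''}\cong u'\cdot\tau'_{M'}$. This proves \eqref{e:conj}. Conjugating the frames by $u$ and $u'$, and using \eqref{e:carry}, we see that $(x,M'',\tau)$ and $(y,M'',\tau')$ are $i$-types.
\end{proof}

\section{Hecke algebras}\label{sec:hecke}

\subsection{}\label{s:basis}
Fix an $(m+1)$-type $(x_0,L,\rho)$ which occurs in $V$. Put $\bF=x_0+\fa_L$, let $\fc_0$ be the alcove of $x_0$, and let $L_0=L\cap G_{x_0}$ be the pointwise fixer of $\bF$. For each alcove $\fc$ of $\bF$, let $\rho_\fc$ be the irreducible representation of $K_\fc$ which splits along $L$ and corresponds to $\rho_L\in\Irr L_0$. By \eqref{e:carry}, these are all $(m+1)$-types. Put $I_\fc=\ind_{K_\fc}^G\rho_\fc$, with its $L^2$ inner product.

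The flat determines $L$, through its ends. Let $\CN$ be the stabilizer in $G$ of the pair $(\bF,\rho_L)$, and let $\CW=\CN/L_0$. This is a discrete group of isometries of $\bF$. It is cocompact, because $\CN$ contains the center of $L$.

As usual, we identify $\Hom_G(I_\fc,I_\fd)$ with the space of compactly supported functions $f:G\to\Hom(\rho_\fc,\rho_\fd)$ satisfying $f(kgk')=\rho_\fd(k)f(g)\rho_\fc(k')$.

\begin{lemma}
Assume that $\rho_\fc$ occurs in $V$. Then $\Hom_G(I_\fc,I_\fd)$ has a basis indexed by $\CW$, in which the element indexed by $nL_0$ has support $K_\fd nK_\fc$. These supports are disjoint.
\end{lemma}

\begin{proof}
Suppose that $f(g)\neq0$. Then $g\cdot\rho_\fc$ and $\rho_\fd$ intertwine. By proposition \ref{s:flat}, there are $k\in K_\fc$ and $k'\in K_\fd$ with $gk\cdot(\bF,\rho_L)=k'\cdot(\bF,\rho_L)$. So $g\in K_\fd\CN K_\fc$. For $n\in\CN$ we have $n\cdot\rho_\fc\cong\rho_{n\fc}$, and by lemma \ref{s:transport}(a),(b) the coset $K_\fd nK_\fc$ supports a space of dimension one.

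If $n,n'\in\CN$ define the same double coset, then $nx$ and $n'x$ are equidistant from $y$, for all $x\in\fc$ and $y\in\fd$. Since $\fc$ and $\fd$ are open in $\bF$, this forces $n=n'$ on $\bF$.
\end{proof}

We write $\sim$ for equality up to a nonzero scalar. Let $\Theta_{\fd,\fc}:I_\fc\to I_\fd$ be a nonzero map supported on $K_\fd K_\fc$. For $w=nL_0$, let $\lambda_w:I_\fc\to I_{w\fc}$ be a unitary isomorphism supported on $nK_\fc$. Comparing supports, we find
\[
\Theta_{\fd,\fc}^*\sim\Theta_{\fc,\fd},\qquad\lambda_w\lambda_{w'}\sim\lambda_{ww'},\qquad\lambda_w\Theta_{\fd,\fc}\sim\Theta_{w\fd,w\fc}\lambda_w.
\]

\subsection{}\label{s:cross}
Let $\fc,\fd$ be adjacent alcoves, with common panel $\fp$ in the wall $H$. Put $J_\fc=\Ind_{K_\fc}^{K_\fp}\rho_\fc$, and define $J_\fd$ similarly. The pointwise fixer $\CW_\fp$ of $\fp$ in $\CW$ is either trivial or generated by the reflection $s$ in $H$.

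\begin{lemma}
All the $\rho_\fc$ occur in $V$. For adjacent alcoves, $J_\fc\cong J_\fd$ and $\Theta_{\fc,\fd}$ is invertible. If $\CW_\fp=1$, then $\Theta_{\fc,\fd}$ is a multiple of a unitary map. If $\CW_\fp=\{1,s\}$, then there is a self-adjoint $t_\fp\sim\Theta_{\fc,\fd}\lambda_s$ in $\End_G(I_\fc)$ whose spectrum is $\{q_\fp,-1\}$, with $q_\fp\ge1$.
\end{lemma}

\begin{proof}
By induction along galleries, we may assume that $\rho_\fc$ occurs in $V$. By lemma \ref{s:basis}, the spaces $\End_{K_\fp}(J_\fc)$ and $\Hom_{K_\fp}(J_\fc,J_\fd)$ have bases indexed by $\CW_\fp$.

If $\CW_\fp=1$, then $J_\fc$ is irreducible, so it occurs in $V$. It contains $\rho_\fd$, which therefore occurs in $V$ too. Hence $J_\fd$ is irreducible as well, and Schur's lemma applies to $\Theta_{\fc,\fd}$.

If $\CW_\fp=\{1,s\}$, then $\fd=s\fc$, so $\rho_\fd$ occurs in $V$ and $J_\fd\cong J_\fc$. The $C^*$-algebra $\End_{K_\fp}(J_\fc)$ has the basis $1$, $t=\Theta_{\fc,\fd}\lambda_s$. As $t^*\sim t$, we may take $t$ self-adjoint. Its trace on $J_\fc$ is zero, because its support does not meet $K_\fc$. So $t$ has two eigenvalues, which are nonzero and of opposite signs, and we rescale it.
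\end{proof}

Suppose that a segment from $\fb$ to $\fd$ meets the alcove $\fc$. Then $K_\fb K_\fc K_\fd=K_\fb K_\fd$, by (B3). A generic segment crosses the walls one at a time, so it follows from the lemma that all the maps $\Theta$ are invertible, and that
\begin{equation}\label{e:add}
\Theta_{\fb,\fc}\Theta_{\fc,\fd}\sim\Theta_{\fb,\fd}.
\end{equation}
In particular, \eqref{e:add} holds when $\fc,\fd$ are adjacent and $\fb$ is on the side of $\fc$. It also holds when $\fb,\fc$ are adjacent and $\fd$ is on the side of $\fc$.

\subsection{}\label{s:pres}
Suppose that the wall $H$ is the mirror of $s\in\CW$. Let $\fc,\fc'$ be alcoves on the same side of $H$, with panels $\fp,\fp'$ in $H$. By \eqref{e:add},
\[
\Theta_{\fc',\fc}\Theta_{\fc,s\fc}\sim\Theta_{\fc',s\fc}\sim\Theta_{\fc',s\fc'}\Theta_{s\fc',s\fc},
\]
so that $\Theta_{\fc',\fc}\,t_\fp\sim t_{\fp'}\Theta_{\fc',\fc}$. Comparing spectra, we get $q_\fp=q_{\fp'}$. We call $H$ \emph{active} if it is a mirror and this number is greater than $1$.

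Across a wall which is not active, $\Theta_{\fc,\fd}$ is a multiple of a unitary map, and so $\Theta_{\fc,\fd}\Theta_{\fd,\fc}$ is a scalar. By induction along a minimal gallery from $\fc$ to $\fd$, we conclude that
\begin{equation}\label{e:add2}
\text{\eqref{e:add} holds if no active wall separates $\fc$ from both $\fb$ and $\fd$.}
\end{equation}

The active walls form a locally finite $\CW$-stable set of mirrors, and $\CW$ contains a cocompact lattice of translations. Their reflections therefore generate a product $W_a$ of irreducible affine Weyl groups, which acts simply transitively on the chambers cut out by the active walls (\cite{Bou}, V.3). Let $C$ be the chamber containing $\fc_0$, let $S$ be the set of reflections in its walls, and let $\Omega$ be its stabilizer in $\CW$. Then $\CW=W_a\rtimes\Omega$. Let $\ell(w)$ be the number of active walls between $C$ and $wC$.

\begin{proposition}
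$\End_G(I_{\fc_0})$ is $*$-isomorphic to an algebra $\CH(\CW,q,\natural)$.
\end{proposition}

\begin{proof}
The invertible elements $T_w\sim\Theta_{\fc_0,w\fc_0}\lambda_w$, $w\in\CW$, form a basis. By \eqref{e:add2}, $T_wT_{w'}\sim T_{ww'}$ whenever $\ell(ww')=\ell(w)+\ell(w')$.

For $\omega\in\Omega$, no active wall separates $\fc_0$ from $\omega\fc_0$, so we may take $T_\omega$ unitary. This defines $\natural$. For $s\in S$, choose an alcove $\fc\subset C$ with a panel $\fp$ in the mirror of $s$. Then $T_s\sim\Theta_{\fc_0,\fc}\,t_\fp\,\Theta_{\fc_0,\fc}^{-1}$, and $\Theta_{\fc_0,\fc}$ is a multiple of a unitary map. So we may take $T_s$ self-adjoint, with $(T_s-q_s)(T_s+1)=0$ and $q_s=q_\fp>1$.

Now let $sw=ws'$, with $s,s'\in S$ and $\ell(sw)>\ell(w)$. Then $T_sT_w=c\,T_wT_{s'}$ for some $c\neq0$, and hence $\{q_s,-1\}=\{cq_{s'},-c\}$. Since $q_sq_{s'}\ne1$, we must have $c=1$ and $q_s=q_{s'}$. Taking for $w$ an alternating word in two simple reflections, we obtain the braid relations. Taking $w\in\Omega$, we obtain the last relation in \eqref{e:rel}. The resulting $*$-homomorphism from $\CH(\CW,q,\natural)$ maps the standard basis to a basis.
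\end{proof}

Let $e$ be a minimal self-adjoint idempotent in $e_\rho\CH(K_{\fc_0})$. Then $\CH(G)e\cong I_{\fc_0}$, and $e\CH(G)e$ is the opposite $*$-algebra of $\End_G(I_{\fc_0})$. The opposite of $\CH(\CW,q,\natural)$ is $\CH(\CW,q,\overline\natural)$, with generators $T_s$ and $T_\omega^{-1}$. So $e$ satisfies part (a) of theorem \ref{s:main}.

\subsection{}\label{s:block}
It remains to identify the representations which contain $\rho$.

\begin{proposition}
An irreducible representation of $G$ contains $\rho$ if and only if it lies in the block of $V$.
\end{proposition}

\begin{proof}
We first consider $L$. Let $L_1$ be the stabilizer of $\bF$ in $L$. It is compact modulo the center of $L$, and $L_1/L_0$ is a lattice of translations.

Suppose that $l\in L$ intertwines $\rho_L$. Fix $P\in\CP(L)$, and take a point $y$ in an alcove of $l\bF$, so far in the direction of $P$ that $N_{x_0}\subset N_y$ and $\oN_y\subset\oN_{x_0}$. By lemma \ref{s:transport}(b), $\rho$ intertwines with the type at $y$ defined by $l\cdot\rho_L$. By proposition \ref{s:flat}, $y\in u\bF$ for some $u\in K_{\fc_0}$. Thus the segment $[x_0,y]\subset X_L$ begins inside $\bF$. It is then parallel to $\fa_L$, so $y\in\bF$ and $l\in L_1$.

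By Mackey's criterion, the irreducible representations of $L$ which contain $\rho_L$ are the $\ind_{L_1}^L\rho_1$, where $\rho_1\in\Irr L_1$ contains $\rho_L$. They are supercuspidal. Any two such $\rho_1$ differ by a character of $L_1/L_0$, and this character extends to an unramified character of $L$. So these representations form exactly one inertial class $[L,\sigma]$ (compare \cite{BK}, 5.4).

Next, let $\pi$ be a smooth representation of $G$, and let $P\in\CP(L)$. We claim that $\pi$ contains $\rho$ if and only if the Jacquet module $\pi_N$ contains $\rho_L$. Write $N_\fc=N\cap K_\fc$.

Suppose that a $\rho_L$-isotypic vector $v$ has nonzero image in $\pi_N$. It is fixed by $\oN_\fc$ when $\fc$ is far in the direction of $P$, and then $e_{N_\fc}e_{\oN_\fc}e_{\rho_L}v\ne0$. So $\pi$ contains $\rho_\fc$. It contains $\rho$ as well, because $I_\fc\cong I_{\fc_0}$.

Conversely, let $E\subset\pi$ be a copy of $\rho$, and put $E_0=E^{\oN_{\fc_0}}\cong\rho_L$. Let $\fd$ be an alcove which meets $x_0+\fa_P^+$. Since $\Theta_{\fc_0,\fd}$ is invertible and supported on $K_{\fc_0}K_\fd$, the $K_\fd$-span of $E$ contains $\rho_\fd$. As $E$ is spanned by $N_{\fc_0}E_0$, and $N_{\fc_0}\subset K_\fd$, we get $e_{\rho_\fd}E_0\ne0$. This space is fixed by $\oN_\fd$, so $e_{N_\fd}$ is injective on it, by lemma \ref{s:split}. Hence $e_{N_\fd}E_0\neq0$. The groups $N_\fd$ exhaust $N$, so $E_0$ has nonzero image in $\pi_N$. This proves the claim.

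By the claim, an irreducible $\pi$ which contains $\rho$ has its cuspidal support in $[L,\sigma]$. Conversely, an irreducible $\pi$ with such cuspidal support embeds in a representation induced from an unramified twist of $\sigma$, through some $P\in\CP(L)$. By Frobenius reciprocity and the claim, it contains $\rho$. Finally, $V$ contains $\rho$, so it belongs to this block.
\end{proof}

Let $\fs$ be the block of $V$. By the proposition, $\CH(G)e$ is a finitely generated projective generator of $\Rep_\fs(G)$. This proves part (b) of theorem \ref{s:main}, since every block contains an irreducible $V$.

\section{Hermitian forms}\label{sec:forms}

\subsection{}\label{s:tiles}
A \emph{marked flat} is a $G$-conjugate of $(\bF,\rho_L)$. A \emph{tile} is a $G$-conjugate $t=(\fc_t,\rho_t)$ of one of the pairs $(\fc,\rho_\fc)$. We say that $g\cdot(\fc,\rho_\fc)$ lies on $g\cdot(\bF,\rho_L)$. Let $K_t$ be the fixer of $\fc_t$, and let $e_t=e_{\rho_t}$. By lemma \ref{s:cross}, every $\rho_t$ occurs in $V$. So proposition \ref{s:flat} says that
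\begin{equation}\label{e:common}
\text{if }e_te_{t'}\neq0,\text{ then }t\text{ and }t'\text{ lie on a common marked flat.}
\end{equation}
The tiles form finitely many $G$-orbits, and the stabilizer of each is open and contains the center of $G$. Hence a bounded subset of $X$ meets only finitely many tiles.

Fix a base point $o\in X$. For a tile $t$, let $z(t)$ be the unique point of $\overline{\fc}_t$ nearest to $o$. For $z\in X$, put
\[
\CT_z=\{t:z\in\overline{\fc}_t\},\qquad\CT_z^<=\{t\in\CT_z:z(t)\ne z\}.
\]
The idempotents $e_t$, $t\in\CT_z$, generate a finite dimensional $C^*$-subalgebra of $\CH(G_z)$. Let $E_z$ be their supremum in this algebra, and let $E_z^<$ be the supremum of those with $t\in\CT_z^<$. Define
\[
p_z=E_z-E_z^<.
\]
This is a self-adjoint idempotent. It lies in $\sum_{t\in\CT_z}\CH(G_z)e_t$, and $p_ze_t=0$ for all $t\in\CT_z^<$.

\begin{lemma}
If $z(t')\neq z$ and $d(o,z(t'))\le d(o,z)$, then $p_ze_{t'}=0$.
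\end{lemma}

\begin{proof}
We may assume that $e_{t_0}e_{t'}\ne0$ for some $t_0\in\CT_z$. By \eqref{e:common}, there is a flat which contains $z$ and has $\fc_{t'}$ as an alcove. Let $\fd$ be the alcove of this flat which has $z$ in its closure, and which lies on the same side as $\fc_{t'}$ of every wall through $z$. Every segment from $z$ to a point of $\fc_{t'}$ starts in $\fd$, and $\overline\fd$ contains an initial piece of $[z,z(t')]$. By strict convexity of the distance from $o$, the set $\overline\fd$ contains points which are strictly nearer to $o$ than $z$. So any tile with alcove $\fd$ belongs to $\CT_z^<$.

Choose $y\in\fc_{t'}$, and a parabolic subgroup $P=MN$ belonging to the flat with $y-z\in\overline{\fa_P^+}$. By (B3),
\[
K_\fd=(\oN\cap K_\fd)(P\cap K_\fd),\qquad\oN\cap K_\fd\subset G_{z,0+},\qquad P\cap K_\fd\subset K_{t'}.
\]
By (B1), $G_{z,0+}\subset K_t$ for all $t\in\CT_z$. Hence
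\begin{equation}\label{e:factor}
K_\fd\subset K_tK_{t'}\quad\text{for all }t\in\CT_z.
\end{equation}

Now $p_ze_{t'}=\sum_\tau p_ze_\tau e_{t'}$, where $\tau$ runs over $\Irr K_\fd$. Suppose that the term indexed by $\tau$ is nonzero. Then $e_te_\tau e_{t'}\ne0$ for some $t\in\CT_z$. By \eqref{e:factor}, this implies $e_te_{t'}\neq0$. So $t$ and $t'$ lie on a common marked flat.

This flat contains the segments from $z$ to $\fc_{t'}$, which cover an open subset of $\fd$. It therefore has $\fd$ as an alcove. If $x\in\fc_t$ is near $z$, then $[x,y]$ meets $\fd$. By lemma \ref{s:transport}(c), $(\fd,\tau)$ is a tile on the same marked flat. It belongs to $\CT_z^<$, so $p_ze_\tau=0$. This is a contradiction.
\end{proof}

\subsection{}\label{s:decomp}
We can now decompose every representation of the block.

\begin{proposition}
We have $p_zp_{z'}=0$ for $z\ne z'$. For every $\pi\in\Rep_\fs(G)$,
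\[
\pi=\bigoplus_{z\in X}p_z\pi,
\]
and the summands are orthogonal for every invariant Hermitian form on $\pi$.
\end{proposition}

\begin{proof}
By taking adjoints, we may assume that $d(o,z')\le d(o,z)$. Let $t'\in\CT_{z'}$. Then $d(o,z(t'))\le d(o,z')\le d(o,z)$. Also $z(t')\neq z$, since otherwise $z$ and $z'$ would be two nearest points of $\overline{\fc}_{t'}$. By lemma \ref{s:tiles}, $p_ze_{t'}=0$. Hence $p_zE_{z'}=0$, and so $p_zp_{z'}=0$.

By section \ref{s:block}, $\pi$ is the sum of the spaces $e_t\pi$. For $z=z(t)$, we have
\[
e_t\pi\subset E_z\pi=p_z\pi+\sum_{t'\in\CT_z^<}e_{t'}\pi,
\]
and $d(o,z(t'))<d(o,z)$ for each $t'$ on the right. Only finitely many tiles meet a given ball. So induction on $d(o,z(t))$ shows that the spaces $p_z\pi$ span $\pi$. They are orthogonal because the $p_z$ are self-adjoint.
\end{proof}

\subsection{}
We prove part (c) of theorem \ref{s:main}. Let $\pi\in\Rep_\fs(G)$. By part (b), $\pi\cong\CH(G)e\otimes_{e\CH(G)e}e\pi$. An invariant Hermitian form on $e\pi$ therefore has a unique invariant extension to $\pi$, namely
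\[
\langle f\otimes v,f'\otimes v'\rangle=\langle(f'^*f)v,v'\rangle.
\]
This gives the bijection. Assume that the form is positive definite on $e\pi$. We have to show that it is positive definite on $\pi$.

Let $J$ be a compact open subgroup, and let $\mu\in\Irr J$. On the isotypic space $\mu\otimes\Hom_J(\mu,\pi)$, the form is the product of the inner product of $\mu$ with a Hermitian form on $\Hom_J(\mu,\pi)$. Different isotypic spaces are orthogonal. So, for a self-adjoint idempotent $f\in\CH(J)$, the form is positive definite on $f\pi$ if and only if it is positive definite on $e_\mu\pi$ for every $\mu$ with $\mu(f)\neq0$. We use this observation three times.

First, with $J=K_{\fc_0}$, it shows that the form is positive definite on $e_\rho\pi$.

Second, let $\fc,\fd$ be adjacent alcoves of $\bF$, with common panel $\fp$. Since $J_\fc\cong J_\fd$ by lemma \ref{s:cross}, the same irreducible representations of $K_\fp$ contain $\rho_\fc$ and $\rho_\fd$. So positivity passes from $e_{\rho_\fc}\pi$ to $e_{\rho_\fd}\pi$. By $G$-invariance, the form is then positive definite on $e_t\pi$ for every tile $t$.

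Third, take $J=G_z$. If $\mu(p_z)\ne0$, then $\mu(e_t)\ne0$ for some $t\in\CT_z$. So the form is positive definite on $p_z\pi$.

By proposition \ref{s:decomp}, the form is positive definite on $\pi$. The converse implication is trivial. This completes the proof of the theorem. \qed

\subsection{}
Finally, we prove corollary \ref{s:main}.

(i) By part (b) of the theorem, $e$ is a full projection in $C^*(G)_\fs$. So this algebra is strongly Morita equivalent to $eC^*(G)e$, which is the completion of $\CH_\fs$ for the supremum of the norms in the unitary representations of $G$. Let $E$ be a $*$-representation of $\CH_\fs$ on a Hilbert space. By parts (b) and (c), $E=e\pi$ for a smooth unitary $\pi$. The Hilbert completion $\overline\pi$ is a unitary representation of $G$ with $e\overline\pi=E$. Hence $eC^*(G)e$ is the enveloping $C^*$-algebra of $\CH_\fs$. Strongly Morita equivalent $C^*$-algebras have homeomorphic spectra (\cite{Ri}).

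(ii) The space $e\pi$ is finite dimensional, and the two conditions are clearly necessary. Assume that they hold. The operators $cT_\omega$, with $|c|=1$ and $\omega\in\Omega$, form a bounded group. Its closure $\Gamma$ is compact, and it permutes the operators $T_s$ by conjugation. Average the given inner product over $\Gamma$. For the new inner product, the $T_s$ are still self-adjoint and the $T_\omega$ are unitary. So $e\pi$ is unitary, and by the theorem so is $\pi$. \qed

\begin{thebibliography}{AFMO}

\bibitem[AB]{AB} P. Abramenko, K. Brown, \emph{Buildings: theory and applications}, Graduate Texts in Math. 248, Springer, 2008.

\bibitem[AFMO]{AFMO} J. Adler, J. Fintzen, M. Mishra, K. Ohara, \emph{Structure of Hecke algebras arising from types}, arXiv:2408.07801; \emph{Reduction to depth zero for tame $p$-adic groups via Hecke algebra isomorphisms}, arXiv:2408.07805.

\bibitem[BC]{BC} D. Barbasch, D. Ciubotaru, \emph{Unitary equivalences for reductive $p$-adic groups}, Amer. J. Math. 135 (2013).

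\bibitem[BM1]{BM1} D. Barbasch, A. Moy, \emph{A unitarity criterion for $p$-adic groups}, Invent. Math. 98 (1989).

\bibitem[BM2]{BM2} D. Barbasch, A. Moy, \emph{Reduction to real infinitesimal character in affine Hecke algebras}, J. Amer. Math. Soc. 6 (1993).

\bibitem[BD]{BD} J. Bernstein, \emph{Le ``centre'' de Bernstein}, r\'edig\'e par P. Deligne, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem[BS]{BS} M. Bestvina, G. Savin, \emph{Bounded contractions for affine buildings}, Proc. Amer. Math. Soc. 148 (2020).

\bibitem[Bou]{Bou} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie}, Chapitres 4--6, Hermann, 1968.

\bibitem[BT]{BT} F. Bruhat, J. Tits, \emph{Groupes r\'eductifs sur un corps local I}, Publ. Math. IH\'ES 41 (1972).

\bibitem[BK]{BK} C. Bushnell, P. Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. 77 (1998).

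\bibitem[Ci1]{Ci1} D. Ciubotaru, \emph{On unitary unipotent representations of $p$-adic groups and affine Hecke algebras with unequal parameters}, Represent. Theory 12 (2008).

\bibitem[Ci2]{Ci2} D. Ciubotaru, \emph{Types and unitary representations of reductive $p$-adic groups}, Invent. Math. 213 (2018).

\bibitem[CMO]{CMO} T. Crisp, E. Meir, U. Onn, \emph{A variant of Harish-Chandra functors}, J. Inst. Math. Jussieu 18 (2019).

\bibitem[Da]{Da} J.-F. Dat, \emph{Finitude pour les repr\'esentations lisses de groupes $p$-adiques}, J. Inst. Math. Jussieu 8 (2009).

\bibitem[Fi]{Fi} J. Fintzen, \emph{Types for tame $p$-adic groups}, Ann. of Math. 193 (2021).

\bibitem[HL]{HL} R. Howlett, G. Lehrer, \emph{Induced cuspidal representations and generalised Hecke rings}, Invent. Math. 58 (1980).

\bibitem[KP]{KP} T. Kaletha, G. Prasad, \emph{Bruhat--Tits theory: a new approach}, Cambridge Univ. Press, 2023.

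\bibitem[MS]{MS} R. Meyer, M. Solleveld, \emph{Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. 647 (2010).

\bibitem[MW]{MW} C. M\oe glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem[Mo]{Mo} L. Morris, \emph{Tamely ramified intertwining algebras}, Invent. Math. 114 (1993).

\bibitem[MP]{MP} A. Moy, G. Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. 116 (1994); \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. 71 (1996).

\bibitem[OS]{OS} E. Opdam, M. Solleveld, \emph{Hermitian duals and generic representations for affine Hecke algebras}, arXiv:2309.04829.

\bibitem[Ri]{Ri} M. Rieffel, \emph{Induced representations of $C^*$-algebras}, Adv. Math. 13 (1974).

\bibitem[SS]{SS} P. Schneider, U. Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997).

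\bibitem[SY]{SY} D. Skodlerack, S. Ye, \emph{Semisimple types for quaternionic forms of $p$-adic classical groups and compatible beta-extensions}, arXiv:2607.01074.

\bibitem[So]{So} M. Solleveld, \emph{Endomorphism algebras and Hecke algebras for reductive $p$-adic groups}, J. Algebra 606 (2022); arXiv:2005.07899.

\end{thebibliography}

\end{document}
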